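# Invariant tori of point vortices persist as Euler flows: quasi-periodic vortex patches in general domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nondegenerate Diophantine invariant torus of the $N$-vortex problem is followed for all time by exact solutions of the two-dimensional Euler equations made of $N$ small vortex patches. This covers KAM tori and nondegenerate periodic orbits, with circulations of either sign and no symmetry assumption. As a consequence, every bounded simply connected domain, and every smooth bounded domain, carries quasi-periodic vortex patches with any prescribed number of frequencies.

## 1. Introduction

### 1.1 Setting

Write $x^\perp=(-x_2,x_1)$ and $[x,y]=x^\perp\cdot y$. The Euler equations for the vorticity $\varpi$ in a domain $\mathbf D\subset\mathbb R^2$ are
$$\partial_t\varpi+\nabla^\perp\psi\cdot\nabla\varpi=0,\qquad \psi(x)=\int G(x,y)\varpi(y)\,dy,\qquad G(x,y)=\tfrac1{2\pi}\log|x-y|+g(x,y).\tag{1.1}$$
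We assume only that $g$ is symmetric, real-analytic, and harmonic in each variable. In the plane $g=0$. In a bounded simply connected domain, $G$ is the Dirichlet Green function. In a smooth bounded domain with zero circulation around the holes, $G$ is the Dirichlet Green function plus a bounded term.

Fix nonzero circulations $\Gamma_1,\dots,\Gamma_N$. Put $G_{ab}=G$ for $a\ne b$ and $G_{aa}=g$. The point vortex system
$$\dot q_a=X_a(q):=\sum_b\Gamma_b\nabla_x^\perp G_{ab}(q_a,q_b)\tag{1.2}$$
has Hamiltonian $H=\frac12\sum\Gamma_a\Gamma_bG_{ab}(q_a,q_b)$ and symplectic form $\Omega_0(p,p')=\sum\Gamma_a[p_a,p_a']$.

### 1.2 Previous results

Concentrated solutions of (1.1) follow (1.2) on bounded time intervals [MP, DDMW], and on intervals of length of order $|\log\varepsilon|$, where $\varepsilon$ is the core size [BM]. Nearly radial vortices are known to stay concentrated for much longer [Me, CW].

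Solutions that follow a given trajectory of (1.2) for all time are known for relative equilibria (see [HM, HW]) and for certain configurations that separate as $t\to\infty$ [DDMP]. For recurrent non-rigid motion there are two results, both periodic.

* Hassainia, Hmidi and Masmoudi [HHM] treat the symmetric leapfrogging of four vortices.
* Hassainia, Hmidi and Roulley [HHR2] treat most orbits of a single vortex in a simply connected domain, and their reflections. They assume a non-constant period and a spectral condition.

Quasi-periodic patches are known near Kirchhoff ellipses [BHM], near annuli [HHR1], and near centered discs in the unit disc [HR]. Roulley [Ro] gave the first examples in non-radial domains. His domains are small, reflection-symmetric perturbations of the disc.

See [Ga] for a survey, [FHM] for periodic oscillations of dipoles, and [EPT] for quasi-periodic flows built from non-interacting pieces. Khanin [Kh] showed that (1.2) has quasi-periodic motions in the plane. To my knowledge, no point vortex motion with two or more frequencies had been desingularized.

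### 1.3 Results

Let $\omega\in\mathbb R^d$ satisfy $|\omega\cdot l|\ge\gamma|l|^{-\tau_0}$ for $l\in\mathbb Z^d\setminus\{0\}$, where $\gamma,\tau_0>0$ and $|l|$ is the sup norm. Write $\partial_\omega=\omega\cdot\partial_\varphi$, and let $\langle\cdot\rangle$ be the mean over $\varphi\in\mathbb T^d$. A *Diophantine torus* is an analytic embedding $q$ of $\mathbb T^d$ into the collision-free configurations with $\partial_\omega q=X(q)$.

Let $V=\partial_\varphi q$ and $L_0=\partial_\omega-DX(q)$. Then $L_0V=0$ and $\Omega_0(V,V)=0$. Suppose $V$ is completed to an analytic frame $(V,W,U)$ of $\mathbb R^{2N}$ with
$$\Omega_0(V,W)=\mathrm{Id},\qquad \Omega_0(W,W)=0,\qquad\Omega_0(V,U)=\Omega_0(W,U)=0 .$$
This is possible when the symplectic normal bundle is trivial, in particular when $d=1$ or $d=N$. In the coordinates $p=Vx+Wy+Un$, the operator $L_0$ reads
$$(x,y,n)\mapsto(\partial_\omega x-B_1y-B_2n,\ \ \partial_\omega y,\ \ Mn-B_3y),\qquad M=\partial_\omega-B_4,\tag{1.3}$$
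with analytic matrices $B_i(\varphi)$. We call the torus **nondegenerate** if, in some such frame:

* **(N1)** $M$ has a bounded inverse on $L^2(\mathbb T^d)$.
* **(N2)** $\omega$ and the columns of the twist matrix $T=\langle B_1+B_2M^{-1}B_3\rangle$ together span $\mathbb R^d$.

For $d=N$, (N1) is void, and (N2) follows from either Kolmogorov's or the isoenergetic condition. For $d=1$, (N2) is automatic, and (N1) says that the Floquet multiplier $1$ has algebraic multiplicity exactly two. In particular, *every* nonconstant periodic orbit of a single vortex is nondegenerate.

**Theorem 1.** *Let $q$ be a nondegenerate Diophantine torus and let $\rho_1,\dots,\rho_N>0$. There are $C,\vartheta>0$ and a set $\mathcal E\subset(0,1)$, with $|(0,\varepsilon_0)\setminus\mathcal E|\le C\varepsilon_0^{1+\vartheta}$ for all $\varepsilon_0<1$, such that the following holds for $\varepsilon\in\mathcal E$.*

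*There are a number $\kappa=1+O(\varepsilon^3)$ and real-analytic maps $Y_a:\mathbb T^d\times\mathbb T\to\mathbb R^2$, with $Y_a=\rho_a(\cos\theta,\sin\theta)+O(\varepsilon^2)$ on a fixed complex strip. The regions $D_a(\varphi)$ bounded by $q_a(\varphi)+\varepsilon Y_a(\varphi,\cdot)$ have area $\pi\rho_a^2\varepsilon^2$, and*
$$\varpi(t)=\frac1\kappa\sum_{a=1}^N\frac{\Gamma_a}{\pi\rho_a^2\varepsilon^2}\,\mathbf 1_{D_a(\omega t)}$$
*solves (1.1) for all $t\in\mathbb R$. If $\det T\neq0$, one can take $\kappa=1$.*

Thus the $a$-th patch boundary stays forever within $O(\varepsilon^3)$ of the circle of radius $\rho_a\varepsilon$ about the point vortex $q_a(\omega t)$. All $d$ frequencies occur, because the centroids are $C^1$-close to the embedding $q$.

In the plane, translation invariance makes tori degenerate. It can be factored out.

**Corollary 2.** *Let $\mathbf D=\mathbb R^2$, $g=0$ and $\sum\Gamma_a\ne0$. Theorem 1 holds for every Diophantine torus that is nondegenerate for the restriction of (1.2) to the symplectic subspace $\{\sum\Gamma_aq_a=0\}$.*

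**Theorem 3.** *Let $\mathbf D$ be a bounded simply connected domain, with no assumption on its boundary, or a smooth bounded domain. For every $d\ge1$, the Euler equations in $\mathbf D$ have solutions $\varpi=\mathbf 1_{D(t)}$ that are quasi-periodic with $d$ Diophantine frequencies. The set $D(t)$ is a union of $d$ disjoint analytic Jordan domains and stays in a compact subset of $\mathbf D$. The same holds in $\mathbb R^2$ with $d+1$ components.*

Unlike the patches in [Ro], ours are disconnected when $d\geq2$. We do not address stability. We also do not treat elliptic tori with $2\le d<N$, or zero total circulation in the plane.

### 1.4 Method

We use a Newton scheme that does not require reversibility or second Melnikov conditions.

1. The boundaries are parametrized by fluid particles, with unknown rotation numbers. The linearized operator then has constant transport coefficients from the outset.
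2. The directions tangent to the torus are split off by symplectic identities, following [LGJV, BB2].
3. The remaining operator is monotone in $\varepsilon^{-2}$, whatever the signs of the $\Gamma_a$. This reflects the classical fact that a disc maximizes the energy. We combine it with a multiscale argument in the tradition of [FS, Bo]. The use of eigenvalue variation and Fubini's theorem to count resonances comes from [BB1].

Theorem 3 also uses Khanin's idea of splitting a vortex into a tight pair. The only KAM result we quote is Kolmogorov's finite-dimensional theorem, in Section 7.

## 2. The equation

### 2.1 Norms

For $0\le\sigma\le\sigma_0$, with $\sigma_0$ small, put $\mu(r)=\sigma r+\sqrt r$. For $f=\sum f_{l,j}e^{i(l\cdot\varphi+j\theta)}$ let
$$\|f\|_\sigma=\sum|f_{l,j}|\,e^{\mu(|l|)+\sigma|j|}.$$
For kernels depending on $(\varphi,\theta,\theta')$, replace $|j|$ by $|j|+|j'|$. These are Banach algebra norms. Let $\|f\|'_\sigma$ be the sum of the norms of the derivatives of order at most two.

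For an operator with Fourier matrix $R(l,j;l',j')$ let
$$|R|_\sigma=\sum_{k,j,j'}e^{\mu(|k|)+\sigma(|j|+|j'|)}\sup_{l-l'=k}|R(l,j;l',j')|.$$
Components that do not depend on $\theta$ are given the index $j=0$. This norm is submultiplicative. It dominates the operator norm for $\|\cdot\|_\sigma$, and also the $L^2$ operator norm, which we write $\|\cdot\|$. For an integral operator in $\theta$ it is comparable to the norm of the kernel.

Conjugating $M$ by a multiplier $e^{\nu(l)}$, where $\nu$ is bounded and has small Lipschitz constant, changes $M$ by a small bounded operator (the argument of [CT]). So (N1) gives $|M^{-1}|_{\sigma_0}<\infty$ for small $\sigma_0$.

By (N2) we can fix a row vector $\ell$ with $T+\omega\ell$ invertible. We take $\ell=0$ if $\det T\ne0$. Then, for analytic $f$,
$$L_0p+bV\omega=f\ \text{ has an analytic solution }(p,b),\ b\text{ constant, whenever }\langle\Omega_0(V,f)\rangle=0.\tag{2.1}$$
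Indeed, in (1.3) take $y=\bar y+\partial_\omega^{-1}f_y$, $n=M^{-1}(f_n+B_3y)$ and $b=-\ell\bar y$. The mean of the first equation determines $\bar y$, and then one solves for $x$.

### 2.2 The functional

Put $w_a=\Gamma_a/(\pi\rho_a^2)$ and $\lambda=\varepsilon^{-2}$. The unknown is $u=(Y,c,\kappa)$, with $c\in\mathbb R^N$. It lies near
$$u^\circ=(Y^\circ,w/2,1),\qquad Y_a^\circ=\rho_a(\cos\theta,\sin\theta).$$
We often omit the index $a$. Let $O_a(\varphi)$ be the region bounded by $Y_a(\varphi,\cdot)$. Its area is $|O_a|=\frac12\int[Y_a,\partial_\theta Y_a]\,d\theta$. Call $u$ *normalized* if $|O_a|=\pi\rho_a^2$ for all $a$ and $\varphi$. To *normalize* $u$ is to multiply each $Y_a$ by $(\pi\rho_a^2/|O_a|)^{1/2}$. Define
$$Z_a=q_a+\varepsilon Y_a,\qquad\psi(x)=\sum_bw_b\int_{O_b}G(x,q_b+\varepsilon y)\,dy,\qquad \mathcal D=\kappa\varepsilon^2\partial_\omega+c_a\partial_\theta,$$
$$E(u)=\varepsilon^{-1}\mathcal DZ-\varepsilon\nabla^\perp\psi(Z).$$
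If $E(u)=0$, the curves $t\mapsto Z_a(\kappa\omega t,\theta+\lambda c_at)$ are particle trajectories. Then $\sum\lambda w_a\mathbf 1_{D_a(\kappa\omega t)}$ solves (1.1). Rescaling time and vorticity by $\kappa$ gives the form in Theorem 1.

Explicitly,
$$E_a=\mathcal DY_a-I_a[Y_a]+\varepsilon\Big(\kappa\partial_\omega q_a-\sum_bw_b\int_{O_b}\nabla_x^\perp G_{ab}(Z_a,q_b+\varepsilon y)\,dy\Big),\tag{2.2}$$
where
$$I_a[Y](\theta)=-\frac{w_a}{2\pi}\int\log|Y(\theta)-Y(\theta')|\,Y_\theta(\theta')\,d\theta'.$$
For normalized $u$ with $\kappa=1$, the bracket in (2.2) is $O(\varepsilon)$, by (1.2).

Write
$$\log|Y(\theta)-Y(\theta')|=\log|e^{i\theta}-e^{i\theta'}|+k_Y,\qquad k_Y=\frac12\sum_\pm\log\frac{Y^\pm(\theta)-Y^\pm(\theta')}{e^{\pm i\theta}-e^{\pm i\theta'}},\tag{2.3}$$
where $Y^\pm=Y\cdot(1,\pm i)$. Convolution with $\frac1{2\pi}\log|1-e^{i\theta}|$ is the multiplier $-1/(2|j|)$ for $j\neq0$, and $0$ for $j=0$. The difference quotients of $e^{ij\theta}$ in (2.3) are sums of $|j|$ monomials of degree at most $|j|+1$. Hence $k_Y$ and $\partial_\theta k_Y$ are bounded holomorphic functions of $Y$ near $Y^\circ$, from $\|\cdot\|_\sigma'$ to $\|\cdot\|_\sigma$.

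For the last term of (2.2), use $\int_Of=\int\!\!\int_0^1f(tY)\,t\,[Y,Y_\theta]\,dt\,d\theta$ and expand $G_{ab}$ in a Taylor series at $(q_a,q_b)$. It follows that $E$ is holomorphic and bounded, from $\|\cdot\|_\sigma'$ to $\|\cdot\|_\sigma$, for $(\varepsilon,u)$ in a fixed complex ball about $(0,u^\circ)$.

Let $dE$ denote the derivative with respect to $Y$. Since $I_a$ is translation invariant, for $p=p(\varphi)$ and normalized $u$ we have
$$dE\,p=\varepsilon^2\big(\kappa\partial_\omega p-DX(q)p+O(\varepsilon)p\big).\tag{2.4}$$

### 2.3 Identities

Let $\mathcal V$ be the space of $N$-tuples of functions of $\theta$ with zero mean. It carries the antisymmetric bilinear form
$$\Omega(h,h')=\sum_aw_a\int(\partial_\theta^{-1}h_a)h_a'\,d\theta.$$
Define
$$\mathcal Lh=\mathcal Dh+\partial_\theta\mathcal Gh,\qquad(\mathcal Gh)_a(\theta)=\sum_bw_b\int G(Z_a(\theta),Z_b(\theta'))h_b(\theta')\,d\theta'.$$
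By the symmetry of $G$, any $\mathcal V$-valued functions $h,h'$ of $\varphi$ satisfy
$$\kappa\varepsilon^2\partial_\omega\Omega(h,h')=\Omega(\mathcal Lh,h')+\Omega(h,\mathcal Lh').\tag{2.5}$$
Put $F=[E,Y_\theta]$ and $v_k=[\partial_kZ,Y_\theta]$, where $\partial_k=\partial_{\varphi_k}$. Let $v=(v_1,\dots,v_d)$.

**Lemma 4.** *(a) For vector fields $\xi$ and scalar functions $\eta$,*
$$[dE\,\xi,Y_\theta]=\mathcal L[\xi,Y_\theta]+[E_\theta,\xi],\qquad dE(\eta Y_\theta)=(\mathcal D\eta)Y_\theta+\eta E_\theta .$$
*(b) If $u$ is normalized, then $v_k$ and $F$ take values in $\mathcal V$, and*
$$\mathcal Lv_k=\varepsilon[\partial_kE,Y_\theta]-[E_\theta,\partial_kZ],\qquad\langle\Omega(v_k,v_m)\rangle=0,\qquad\langle\Omega(v_k,F)\rangle=0 .$$

*Proof.* All terms, and the normalization map, are holomorphic. So it suffices to treat real data.

(a) We have $F=[\varepsilon^{-1}\mathcal DZ,Y_\theta]+\partial_\theta(\psi(Z))$. Put $h=[\xi,Y_\theta]$. Since $\psi$ is $C^1$, Hadamard's formula shows that the variation of $\psi(Z)$ is
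$$\varepsilon\nabla\psi\cdot\xi+\mathcal Gh=[E-\varepsilon^{-1}\mathcal DZ,\xi]+\mathcal Gh .$$
Hence
$$dF\,\xi=[\mathcal D\xi,Y_\theta]+[\xi,\mathcal DY_\theta]+\partial_\theta[E,\xi]+\partial_\theta\mathcal Gh=\mathcal Lh+\partial_\theta[E,\xi].$$
Comparing with $dF\,\xi=[dE\,\xi,Y_\theta]+[E,\xi_\theta]$ gives the first identity. The second holds because a reparametrization does not change $\psi$.

(b) We have $\int v_k\,d\theta=\varepsilon\partial_k|O|=0$ and $F=\kappa\varepsilon\,v\omega+\partial_\theta(\psi(Z))$. So both lie in $\mathcal V$. As a function of $Z$, $E$ commutes with translations in $\varphi$. Thus $\varepsilon\partial_kE=dE(\partial_kZ)$, and (a) gives the formula for $\mathcal Lv_k$.

The form $v_k\,d\theta$ on each curve does not depend on the parametrization. To compute $\Omega(v_k,v_m)$ we may therefore take $Y=\sqrt{2r}\,(\cos\theta,\sin\theta)$. Then $v_k=[\partial_kq,Y_\theta]+\varepsilon\partial_kr$. With $\mathsf m_a=\int_{O_a}y\,dy$,
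$$\Omega(v_k,v_m)=\Omega_0(\partial_kq,\partial_mq)+\varepsilon\sum_aw_a\big([\partial_kq_a,\partial_m\mathsf m_a]-[\partial_mq_a,\partial_k\mathsf m_a]\big)+\varepsilon^2\Omega(\partial_kr,\partial_mr).$$
Each of the three terms has zero mean, by integration by parts in $\varphi$.

Finally,
$$\Omega(v_k,F)=\kappa\varepsilon\,\Omega(v_k,v\omega)-\sum_aw_a\int\psi(Z_a)v_{k,a}\,d\theta .$$
The last sum is $\varepsilon\partial_k$ of the energy $\frac12\iint G\varpi\varpi$ of $\varpi=\sum\lambda w_a\mathbf 1_{D_a(\varphi)}$. So its mean vanishes. ∎

Split $\mathcal V=\mathcal V_1\oplus\mathcal V_2$ into the modes $|j|=1$ and $|j|\ge2$, with projections $\pi_1,\pi_2$. The splitting is $\Omega$-orthogonal. We identify $\mathcal V_1$ with $\mathbb C^{2N}$ through $p\mapsto[p,Y^\circ_\theta]$. Under this identification $\Omega$ becomes $\Omega_0$. Let $\mathcal H$ be the multiplier $i\operatorname{sgn}j$.

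## 3. An approximate solution

**Lemma 5.** *For every $m_0\ge4$ there is a normalized $u_0(\varepsilon)$ with $E(u_0)=O(\varepsilon^{m_0})$. It is holomorphic near $\varepsilon=0$, real for real $\varepsilon$, and analytic in $(\varphi,\theta)$ on a fixed strip. Moreover*
$$Y=Y^\circ+\varepsilon^2Y^{(2)}+O(\varepsilon^3),\qquad c=w/2+O(\varepsilon^3),\qquad\kappa=1+O(\varepsilon^3),\tag{3.1}$$
*where $Y^{(2)}$ contains only the modes $|j|\le1$. If $\ell=0$ then $\kappa=1$.*

*Proof.* Let $dE^\circ$ be $dE$ at $(\varepsilon,u)=(0,u^\circ)$. For the first step identify $\mathbb R^2$ with $\mathbb C$. We have $I[Y^\circ]=\frac w2Y^\circ_\theta$. By the mean value property, the sum in (2.2) at $u^\circ$ equals $\sum_b\Gamma_b\nabla_x^\perp G_{ab}(Z_a,q_b)$, which is antiholomorphic in $Z_a$. Therefore
$$E(u^\circ)=\sum_{k\ge1}\varepsilon^{k+1}b_k(\varphi)e^{-ik\theta}.$$

We claim that $dI\,\xi=0$ at $Y^\circ$ for $\xi=be^{-ik\theta}$, $k\geq1$. By scaling, take $\rho=1$, and write $z=e^{i\theta}$. Varying $Y_\theta$ in $I$ gives $-\frac{iw}2\xi$. The variation of the logarithm is $-\operatorname{Re}\big(b\sum_{p=1}^kz^{-p}z'^{\,p-k-1}\big)$, and it contributes $+\frac{iw}2\xi$. This proves the claim.

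So $dE^\circ\xi=-\frac{ikw}2\xi$. Add to $Y^\circ$ suitable multiples of $\varepsilon^2b_1e^{-i\theta}$ and $\varepsilon^3b_2e^{-2i\theta}$, and normalize. For normalized $u$ with $\kappa=1$, (2.2) has no term linear in $\varepsilon$. Hence $E=O(\varepsilon^4)$.

Now suppose $E=\varepsilon^mE_m+O(\varepsilon^{m+1})$ with $m\ge4$, and put $F_m=[E_m,Y_\theta^\circ]$. By Lemma 4(b), $F_m$ takes values in $\mathcal V$ and $\langle\Omega_0(V,\pi_1F_m)\rangle=0$. We remove $E_m$ in four steps.

1. Use (2.1) to solve $L_0p+bV\omega=-\pi_1F_m$. Add $\varepsilon^{m-2}p$ to $Y$ and $\varepsilon^{m-1}b$ to $\kappa$. By (2.2) and (2.4), this removes $\pi_1F_m$.
2. By Lemma 4(a), $[dE^\circ\xi,Y_\theta^\circ]=\frac w2(\partial_\theta-\mathcal H)[\xi,Y_\theta^\circ]$. This multiplier is invertible on $\mathcal V_2$. So adding a term $\varepsilon^m\xi$ with $[\xi,Y^\circ_\theta]\in\mathcal V_2$ removes $\pi_2F_m$. Now $E_m=tY_\theta^\circ$ for a scalar function $t$.
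3. Add a term $\varepsilon^m\eta Y^\circ_\theta$ to make $t$ independent of $\theta$.
4. Solve $\partial_\omega\bar\eta+c'=-t$ with $c'$ constant. Replace $Y(\varphi,\theta)$ by $Y(\varphi,\theta+\varepsilon^{m-2}\bar\eta(\varphi))$, and $c$ by $c+\varepsilon^mc'$.

The areas have changed by $O(\varepsilon^{m+2})$. After normalizing, $E=O(\varepsilon^{m+1})$. The only corrections of order $\varepsilon^2$ are $p$ and $\bar\eta Y^\circ_\theta$, for $m=4$. They have only modes $|j|\le1$. ∎

The order $m_0$ will be fixed in Section 6, depending only on $d$ and $\tau_0$. We decrease $\sigma_0$ so that Lemma 5 holds in the norm $\|\cdot\|'_{\sigma_0}$.

## 4. The linearized operator

Fix a large $\lambda_*$ and put $\varepsilon_*=\lambda_*^{-1/2}$. In Sections 4–6, $\lambda$ lies in the complex $1$-neighborhood of $[\lambda_*,2\lambda_*]$, $\varepsilon=\lambda^{-1/2}$, $\sigma\in[\sigma_0/2,\sigma_0]$, and
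$$\|u-u_0(\varepsilon)\|_\sigma'<\varepsilon_*^3.\tag{4.1}$$
Thus (3.1) holds for $u$. Constants $C$ do not depend on $\lambda_*,\lambda,\sigma$ or $u$.

Let $L=(\lambda/\kappa)\mathcal L$. On $\mathcal V_2$ define
$$D=\partial_\omega+\alpha_a\partial_\theta-\beta_a\mathcal H,\qquad\alpha_a=\frac{\lambda c_a}\kappa,\qquad\beta_a=\frac{\lambda w_a}{2\kappa}.$$
Both $\alpha_a$ and $\beta_a$ equal $\lambda w_a/2+O(\varepsilon)$.

**Lemma 6.** *On $\mathcal V_1\oplus\mathcal V_2$ we have $L=L_0\oplus D+\mathcal R$, where $\mathcal R$ acts pointwise in $\varphi$ and $|\mathcal R|_\sigma\le C\varepsilon_*$.*

*Proof.* By (2.3), $L$ is $\partial_\omega+\alpha\partial_\theta-\beta\mathcal H$ plus the integral operator with kernel
$$\frac{\lambda w_b}\kappa\,\partial_\theta\Big(\frac{\delta_{ab}}{2\pi}k_{Y_a}+G_{ab}(Z_a(\theta),Z_b(\theta'))-G_{ab}(Z_a(\theta),q_b)\Big).$$
The subtracted term acts as zero on $\mathcal V$.

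By (3.1), $\partial_\theta k_Y$ is $\varepsilon^2$ times a combination of $e^{\pm i(\theta+\theta')}$, plus $O(\varepsilon^3)$. The $\theta$-derivative of the other two terms is $\varepsilon^2$ times a bilinear expression in $\partial_\theta Y^\circ_a(\theta)$ and $Y_b^\circ(\theta')$, plus $O(\varepsilon^3)$. On $\mathcal V_1$ the multiplier $\alpha\partial_\theta-\beta\mathcal H$ is $O(\varepsilon)$. Hence
$$L=(\partial_\omega+B(\varphi))\oplus D+O(\varepsilon)$$
for a matrix $B$ that does not depend on $\varepsilon$ or $u$.

To identify $B$, take $u=u_0$ and $h=[p,Y_\theta]$ with $p$ constant. Then $\pi_1h=p+O(\varepsilon^2)$ and $\pi_2h=O(\varepsilon^3)$, so $Lh=Bp+O(\varepsilon)$. Lemma 4(a) and (2.4) give $Lh=-DX(q)p+O(\varepsilon)$. Thus $B=-DX(q)$. ∎

We now adapt the frame to $u$. If $u$ is not normalized, replace $v$ by its part with zero mean in $\theta$. By (3.1),
$$v=V+O(\varepsilon^2),\qquad\pi_2v=O(\varepsilon^3),\tag{4.2}$$
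and the same bounds hold for first derivatives. For $z\in\mathcal V_2$ put $\zeta=Un+z$, and define
$$\tilde W=W\,\Omega(v,W)^{-1},\qquad\Pi\zeta=\zeta-\tilde W\,\Omega(v,\zeta),\qquad\Phi(x,y,n,z)=vx+\tilde Wy+\Pi\zeta .$$
We have $\Omega(v,\tilde W)=\mathrm{Id}$, $\Omega(\tilde W,\tilde W)=0$ and $\Omega(\tilde W,\zeta)=0$. So for $h=\Phi(x,y,n,z)$ and $\zeta'=Un'+z'$,
$$\Omega(v,h)=\Omega(v,v)x+y,\qquad\Omega(h,\Pi\zeta')=\Omega(\zeta,\zeta').\tag{4.3}$$

Write $\Phi=\Phi_0+\Phi_1$, with $\Phi_0(x,y,n,z)=Vx+Wy+Un+z$. By (4.2), $|\Phi_1|_\sigma=O(\varepsilon^2)$, so $\Phi$ is invertible. The rows and columns of $\Phi_1$ that belong to $\mathcal V_2$ are $O(\varepsilon^3)$. These bounds survive one derivative.

Let $\hat L_0$ be the direct sum of (1.3) and $D$. Then
$$L\Phi-\Phi\hat L_0=\mathcal R\Phi+(L_0\oplus D)\Phi_1-\Phi_1\hat L_0 .$$
On the right, $\partial_\omega$ falls only on the coefficients of $\Phi_1$, and the large multiplier $\alpha\partial_\theta-\beta\mathcal H$ meets only the $O(\varepsilon^3)$ entries. Hence
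$$\hat L:=\Phi^{-1}L\Phi=\hat L_0+\hat{\mathcal R},\qquad|\hat{\mathcal R}|_\sigma\le C\varepsilon_*,\tag{4.4}$$
where $\hat{\mathcal R}$ acts pointwise in $\varphi$. Eliminating $n$ from the $(n,z)$ block of $\hat L$ leaves the operator
$$A=D+R,\qquad R=\hat{\mathcal R}_{zz}-\hat{\mathcal R}_{zn}(M+\hat{\mathcal R}_{nn})^{-1}\hat{\mathcal R}_{nz}.$$

**Lemma 7.**

*(a) $R$ is holomorphic in $(\lambda,u)$, and $|R|_\sigma\le C\varepsilon_*$.*

*(b) $\|e^{-ik\cdot\varphi}Re^{ik\cdot\varphi}-R\|\le C|\omega\cdot k|$ for $k\in\mathbb Z^d$.*

*(c) For real $(\lambda,u)$, the operator $S=w\,\partial_\theta^{-1}A$ is Hermitian.*

*Proof.* Part (a) follows from (4.4) and a Neumann series.

Conjugation by $e^{ik\cdot\varphi}$ fixes $\hat{\mathcal R}$ and adds $i\omega\cdot k$ to $M$. The resolvent identity gives (b).

By (4.3), the $(n,z)$ block of $\hat L$ is represented by the form $\langle\Omega(L\Pi\zeta,\Pi\zeta')\rangle$. This form is symmetric by (2.5). Choose $n=-(M+\hat{\mathcal R}_{nn})^{-1}\hat{\mathcal R}_{nz}z$, and choose $n'$ in the same way from $z'$. The form becomes $\langle\Omega(Az,z')\rangle$. So $S$ is symmetric and real, which gives (c). ∎

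## 5. Small divisors

View $A$ as an operator on $\ell^2(\mathbb Z^d;\mathcal V_2)$. The entries of its diagonal part are
$$D_{l,a,j}=i(\omega\cdot l+\alpha_aj-\beta_a\operatorname{sgn}j),\qquad|j|\ge2 .$$
A *rectangle* is a product of integer intervals. Let $Q_K(l)$ be the cube of radius $K$ about $l$. For a rectangle $\Lambda$, let $A_\Lambda$ and $S_\Lambda$ be the compressions to $l\in\Lambda$, with all $j$ retained. The operator $S_\Lambda$ is bounded, and $\|A_\Lambda^{-1}\|\le C\|S_\Lambda^{-1}\|$. A non-invertible operator is assigned inverse norm $\infty$.

Set
$$a_0=3d+7,\qquad\chi=4a_0+9,\qquad\tau=\chi(\tau_0+d+1)+2,\qquad\delta_K=K^{1-\tau}.$$
Let $K_0$ be the largest power of two not exceeding $\varepsilon_*^{-1/(2\chi\tau)}$. A *scale* is a power of two $K\ge K_0$. All scales are large when $\lambda_*$ is large.

At scale $K$, call $l$ *near* if $|\omega\cdot l|\le\lambda_*K^2$, and *far* otherwise. Fix a maximal set $\Theta_K\ni0$ of near sites whose values $\omega\cdot l$ are $K^{-\tau}$-separated. Then $|\Theta_K|\le3\lambda_*K^{\tau+2}$. Call $l\in\Theta_K$ *$\delta$-bad* if $\|S_\Lambda^{-1}\|>1/\delta$ for some rectangle $\Lambda\subset Q_K(l)$.

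**Condition $\mathrm C_K(\delta)$** consists of two requirements.

* **(i)** For $|l|\le4K^\chi$ and all $a$: $|\omega\cdot l+\alpha_aj|\ge\delta$ for $j\ne0$, and $|D_{l,a,j}|\ge\delta$ for $|j|\ge2$.
* **(ii)** At most $K^{3d+6}$ points of $\Theta_K$ are $\delta$-bad, and $0$ is not $\delta$-bad.

In (i), only $|j|\le CK^\chi$ matters. Hence
$$\mathrm C_K(2\delta_K)\text{ implies }\mathrm C_K(\delta_K)\text{ after any change of }\alpha,\beta,R\text{ of size at most }K^{-\tau-\chi}.\tag{5.1}$$
Here $R$ is measured in operator norm, and the change may be complex.

**Lemma 8 (measure).** *Let $u(\lambda)$ be real and defined on a closed set $\mathcal O\subset[\lambda_*,2\lambda_*]$. Suppose that*
$$\mathfrak d(\lambda)=(\alpha-\lambda w/2,\ \beta-\lambda w/2,\ R)$$
*has Lipschitz constant $O(\varepsilon_*)$ on $\mathcal O$. Then $\mathrm C_K(2\delta_K)$ holds on a closed subset of $\mathcal O$ whose complement in $\mathcal O$ has measure at most $C\lambda_*/K$.*

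*Proof.* Closedness follows from continuity. Each divisor in (i) is monotone in $\lambda$, at a rate bounded below. So (i) fails on a set of measure at most $CK^{\chi(d+1)}\delta_K\le C/K$.

The entries of $w\partial_\theta^{-1}D$ are $w_a(\omega\cdot l/j+\alpha_a-\beta_a/|j|)$. Since $\frac12w_a^2(1-1/|j|)\ge\frac14w_a^2$, we get
$$S_\Lambda(\lambda)-S_\Lambda(\lambda')\ge C^{-1}(\lambda-\lambda')\qquad\text{for }\lambda>\lambda'\text{ in }\mathcal O.$$

Let $l$ be near and $\Lambda\subset Q_K(l)$. Then $S_\Lambda\ge1$ on the modes $|j|\ge CK^2$. So the spectrum of $S_\Lambda$ below $1$ lies among its first $CK^{d+2}$ min-max values. Each of these values increases at rate at least $C^{-1}$. It therefore lies in $[-2\delta_K,2\delta_K]$ only on a set of measure at most $C\delta_K$.

There are at most $CK^{2d}$ rectangles in $Q_K(l)$. So each $l\in\Theta_K$, including $0$, is $2\delta_K$-bad on a set of measure at most $CK^{3d+2}\delta_K$. The number of bad points thus has integral at most $C\lambda_*K^{3d+5}$. Markov's inequality finishes the proof. ∎

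Call $l\in\mathbb Z^d$ *$K$-resonant* if $\|A_\Lambda^{-1}\|>K^\tau$ for some rectangle $\Lambda\subset Q_K(l)$.

**Lemma 9 (sparseness).** *Under $\mathrm C_K(\delta_K)$, the site $0$ is not $K$-resonant, and every cube of radius $K^\chi$ contains at most $K^{a_0}$ $K$-resonant sites.*

*Proof.* Let $l$ be near. Choose $l^*\in\Theta_K$ with $|\omega\cdot(l-l^*)|<K^{-\tau}$. By Lemma 7(b), translating $\Lambda$ by $l^*-l$ changes $S_\Lambda$ by at most $CK^{-\tau}\le\delta_K/2$. If $l^*$ is not $\delta_K$-bad, it follows that $\|A_\Lambda^{-1}\|\le C/\delta_K\le K^\tau$ for all $\Lambda\subset Q_K(l)$. So $l$ is not resonant. This applies to $l=l^*=0$.

By the Diophantine condition, two sites in a cube of radius $K^\chi$ cannot share the same $l^*$. The cube therefore contains at most $K^{3d+6}$ near resonant sites.

Let $l$ be far. On $Q_K(l)$ we have $|D_{l',a,j}|\ge1$ for $|j|\le K$. Suppose that all entries of $D$ on $Q_K(l)$ have modulus at least $\delta_K/2$. Then
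$$\|R_\Lambda D_\Lambda^{-1}\|\le C\varepsilon_*(1+2e^{-\sigma K}/\delta_K)\le\tfrac12,$$
and $l$ is not resonant. So a far resonant site lies within distance $K$ of a site $l'$ with $|D_{l',a,j}|<\delta_K/2$ for some $a,j$.

For fixed $a$ and $\operatorname{sgn}j$, a cube of radius $2K^\chi$ contains at most one such $l'$. Indeed, subtracting two such entries would contradict (i) or the Diophantine condition. This gives at most $2N(2K+1)^d$ far resonant sites. ∎

**Lemma 10 (decay).** *Assume $\mathrm C_m(\delta_m)$ for all scales $m\le K$. Let $\Lambda$ be a rectangle in a cube of radius $K$, with $\|A_\Lambda^{-1}\|\le K^\tau$. Then the blocks of the inverse satisfy*
$$\|A_\Lambda^{-1}(x,y)\|\le\exp\big(K^{1/4}-\mu(|x-y|)\big),\qquad x,y\in\Lambda.$$

*Proof.* If $K\le K_0^\chi$, then $K^\tau|R|_\sigma\le C\varepsilon_*^{1/2}$. So $\|D_\Lambda^{-1}\|\le2K^\tau$, and the Neumann series gives the bound $4K^\tau e^{-\mu(|x-y|)}$.

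Otherwise we use induction. Let $m$ be the least power of two with $m^\chi\ge K$, so that $K_0<m<2K^{1/\chi}$. Let $B$ be the set of $m$-resonant sites in $\Lambda$. By Lemma 9, $|B|\le m^{a_0}$.

Fix $y$. Let $d_*(x)$ be the distance from $y$ to $x$ in the pseudometric on $\mathbb Z^d$ obtained by giving each cube $Q_m(b)$, $b\in B$, diameter zero. Then $d_*$ is $1$-Lipschitz, it is constant on each of these cubes, and $d_*(x)\ge|x-y|-2m|B|$. Put
$$\nu(x)=\mu(d_*(x)+m)-\mu(m).$$
For $r=|x-x'|$, concavity gives $\nu(x)-\nu(x')\le\mu(r+m)-\mu(m)$. Thus
$$\nu(x)-\nu(x')\le\mu(r),\qquad\text{and}\qquad\nu(x)-\nu(x')\le\mu(r)-\tfrac12\sqrt m\quad\text{if }r\ge m.\tag{5.2}$$

Let $A_\Lambda h=f$, where $f$ is a unit vector supported at $y$. Put $\tilde h=e^\nu h$ and $\mathsf h=\max_x\|\tilde h(x)\|$. Note that $\|R(x,x')\|\le e^{-\mu(|x-x'|)}$.

For $x\notin B$, let $\Lambda'=Q_m(x)\cap\Lambda$. On $\Lambda'$ we have $h=A_{\Lambda'}^{-1}(f-R\mathbf 1_{\Lambda\setminus\Lambda'}h)$. The induction hypothesis, subadditivity of $\mu$, and (5.2) give
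$$\|\tilde h(x)\|\le e^{m^{1/4}}\big(1+|\Lambda|^2e^{-\sqrt m/2}\,\mathsf h\big)\qquad(x\notin B).\tag{5.3}$$

On the other hand,
$$(A_\Lambda\tilde h)(x)=f(x)+\sum_{x'\in\Lambda}\big(1-e^{\nu(x)-\nu(x')}\big)R(x,x')\tilde h(x').$$
By (5.2), every coefficient in this sum has norm at most $1$. If $x'\in B$, the coefficient vanishes for $|x-x'|\le m$, and has norm at most $e^{-\sqrt m/2}$ otherwise. Therefore
$$\mathsf h\le K^\tau\Big(1+|\Lambda|^2e^{-\sqrt m/2}\,\mathsf h+|\Lambda|^2\max_{x\notin B}\|\tilde h(x)\|\Big).$$
Insert (5.3). Since $K^\tau$ and $|\Lambda|$ are bounded by powers of $m$, the terms containing $\mathsf h$ can be absorbed on the left. We obtain $\mathsf h\le e^{2m^{1/4}}$.

Finally, $\nu(x)\ge\mu(|x-y|)-\mu(2m^{a_0+1})-\mu(m)$. Hence $\|h(x)\|\le\exp(m^{a_0+2}-\mu(|x-y|))$, and $m^{a_0+2}\le K^{1/4}$. ∎

Let $\mathbf 1_K$ be the projection onto $|l|\le K$, and put $J_K=A_{Q_K(0)}^{-1}\mathbf 1_K$.

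**Proposition 11.** *Assume $\mathrm C_m(\delta_m)$ for all scales $m\le K$. For $0<2s\le\sigma$, with $C$ independent of $K$,*
$$\|J_Kf\|_{\sigma-s}\le Ce^{C/s}\|f\|_\sigma,\qquad\|AJ_Kf-f\|_{\sigma-2s}\le Ce^{C/s-sK}\|f\|_\sigma .$$

*Proof.* We first show that, for every power of two $m\le K$ and every $\sigma'\le\sigma$,
$$\|J_mf\|_{\sigma'}\le C\exp(2m^{1/4})\|f\|_{\sigma'}.$$
For $m<K_0$ this follows from $|D_{l,a,j}|\ge1$ on $Q_m(0)$.

For $m\ge K_0$, Lemmas 9 and 10 give the required decay of $h=J_mf$ in $l$, with $\ell^2$ norms in $j$. The entries of $R$ decay exponentially in $j$, so this bounds $\|Rh\|_{\sigma'}$. Now use $h=D^{-1}\mathbf 1_m(f-Rh)$ and (i).

Next,
$$f-AJ_mf=(1-\mathbf 1_m)(f-RJ_mf),\qquad J_{2m}f-J_mf=J_{2m}(f-AJ_mf).$$
So $\|J_{2m}f-J_mf\|_{\sigma-s}\le C\exp(5m^{1/4}-sm)\|f\|_\sigma$. Summing over $m$ gives the first estimate. The second follows from the first estimate and the first identity with $m=K$. ∎

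## 6. Proof of Theorem 1

### 6.1 The Newton step

Let $P$ denote quantities of the form $C(K/\varepsilon_*)^pe^{C/s}$. The constants may grow from line to line, but $p$ depends only on $d$ and $\tau_0$. In particular, $p$ does not depend on $m_0$.

**Proposition 12.** *Let $u$ be normalized and satisfy (4.1). Assume $\mathrm C_m(\delta_m)$ for all scales $m\le K$. Let $0<s<\sigma_0/2$, $\|E(u)\|_\sigma\le\mathfrak e$ and $P\mathfrak e\le1$. Then there is a normalized $u_+$ with*
$$\|u_+-u\|'_{\sigma-s}\le P\mathfrak e,\qquad\|E(u_+)\|_{\sigma-s}\le P\mathfrak e\,(\mathfrak e+e^{-sK/C}).$$
*It depends holomorphically on $(\lambda,u)$ and is real for real data. If $\ell=0$, then $\kappa$ is unchanged.*

*Proof.* There are finitely many operations below, and each uses a fixed fraction of the loss $s$. Call a term *negligible* if its norm is at most $P\mathfrak e(\mathfrak e+e^{-sK/C})$.

*Step 1: $\hat L$ is almost triangular.* By Lemma 4(b), $Lv=O(P\mathfrak e)$. By (2.5), $\partial_\omega\Omega(v,v)=O(P\mathfrak e)$. Since $\langle\Omega(v,v)\rangle=0$, this gives $\Omega(v,v)=O(P\mathfrak e)$.

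We have $L(vx)=v\,\partial_\omega x+(Lv)x$. So the $x$-column of $\hat{\mathcal R}$ is $O(P\mathfrak e)$.

By (2.5), $\Omega(v,Lh)=\partial_\omega\Omega(v,h)-\Omega(Lv,h)$. Apply (4.3) to $h=\Phi(x,y,n,z)$ and to $Lh$. This shows that the $y$-component of $\hat L(x,y,n,z)$ equals $\partial_\omega y$, up to $P\mathfrak e$ times the norm of $(x,y,n,z)$.

Put $f=-(\lambda/\kappa)\Phi^{-1}F=O(P\mathfrak e)$. By (4.3) and $\langle\Omega(v,F)\rangle=0$, we have $\langle f_y\rangle=O(P\mathfrak e^2)$.

*Step 2: the normal displacement.* We solve
$$\hat L(x,y,n,z)+(b\omega,0,0,0)=f$$
up to negligible terms. Drop the small terms identified in Step 1. Take
$$y=\bar y+\partial_\omega^{-1}(f_y-\langle f_y\rangle),\qquad b=-\ell\bar y .$$
Solve the $(n,z)$ equations by eliminating $n$ and using $J_K$ in place of $A^{-1}$.

It remains to choose the constant $\bar y$ so that the $x$-equation is solvable. Apply Proposition 11 with the fixed loss $\sigma_0/4$. It shows that the part of $(n,z)$ linear in $\bar y$ is $(M^{-1}B_3\bar y,0)+O(\varepsilon_*|\bar y|)$, uniformly in $K$. So the coefficient of $\bar y$ in the mean of the $x$-equation is
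$$-(T+\omega\ell)+O(\varepsilon_*),$$
which is invertible. This determines $\bar y$, and then $x$ with $\langle x\rangle=0$.

Put $h=\Phi(x,y,n,z)$. By Proposition 11, $h$ and $b$ are $O(P\mathfrak e)$, and
$$Lh+b\,v\omega+(\lambda/\kappa)F\quad\text{is negligible.}\tag{6.1}$$

*Step 3: the tangential displacement.* Let $\mathsf n=-Y_\theta^\perp/(Y_\theta\cdot Y_\theta)$, so that $[\mathsf n,Y_\theta]=1$. Put $\delta\kappa=\kappa\varepsilon b$ and
$$E'=E+dE(h\mathsf n)+\delta\kappa\,\varepsilon\,\partial_\omega Z .$$
By Lemma 4(a),
$$[E',Y_\theta]=F+\mathcal Lh+\kappa\varepsilon^2b\,v\omega+[E_\theta,h\mathsf n].$$
This is negligible by (6.1). So, up to a negligible term, $E'=tY_\theta$ with $t=[\mathsf n,E']=O(P\mathfrak e)$.

Solve $\mathcal D\eta+\delta c=-\mathbf 1_Kt$, with $\delta c$ constant and $\eta$ of zero mean. The divisors are $i\kappa\varepsilon^2(\omega\cdot l+\alpha_aj)$. They are controlled by (i) and the Diophantine condition. So $\eta$ and $\delta c$ are $O(P\mathfrak e)$.

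Add $(h\mathsf n+\eta Y_\theta,\delta c,\delta\kappa)$ to $u$. By Lemma 4(a) and Taylor's formula, the new value of $E$ is negligible. Since $\int h\,d\theta=0$, the areas change by $O(P\mathfrak e^2)$. Normalizing gives $u_+$. Every operation used is holomorphic and commutes with complex conjugation. ∎

### 6.2 Iteration

Put
$$K_i=2^iK_0,\qquad s_i=\frac{\sigma_0}{4(i+1)^2},\qquad\sigma_{i+1}=\sigma_i-s_i,\qquad\mathfrak e_i=\varepsilon_*^{(m_0-1)(3/2)^i},$$
and $r_0=1$, $r_{i+1}=K_i^{-\tau-\chi-1}$. Let $P_i$ be the constant of Proposition 12 for $(K_i,s_i)$. Fix $m_0$ large in terms of $p$. For $\lambda_*$ large and all $i\ge0$,
$$P_i\le\mathfrak e_i^{-1/4},\qquad e^{-s_iK_i/C}\le\mathfrak e_i,\qquad\mathfrak e_i^{1/4}\le\varepsilon_*^32^{-i}r_{i+1}.\tag{6.2}$$

We construct closed sets $[\lambda_*,2\lambda_*]=\mathcal O_0\supset\mathcal O_1\supset\cdots$ and normalized functions $u_i(\lambda)$. Each $u_i$ is holomorphic on the complex $r_i$-neighborhood $\mathcal U_i$ of $\mathcal O_i$ and real for real $\lambda$. They satisfy
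$$\|E(u_i)\|_{\sigma_i}\le\mathfrak e_i,\qquad\|u_{i+1}-u_i\|'_{\sigma_{i+1}}\le\mathfrak e_i^{3/4}.$$

Lemma 5 supplies $u_0$. Suppose $u_0,\dots,u_i$ have been built. They lie in the ball (4.1) with half the radius. Let $\mathfrak d_k(\lambda)$ be the data of Lemma 8 for $u_k$.

These data are holomorphic and $O(\varepsilon_*)$ on the ball (4.1). By Cauchy's estimate and (6.2), for $k<i$,
$$|\mathfrak d_{k+1}-\mathfrak d_k|\le C\varepsilon_*^{-2}\mathfrak e_k^{3/4}\le\varepsilon_*2^{-k}r_{k+1}\quad\text{on }\mathcal U_{k+1}.\tag{6.3}$$
A holomorphic function bounded by $1$ on the $r$-neighborhood of a set is $C/r$-Lipschitz on its $r/2$-neighborhood. Hence $\mathfrak d_i$ is $C\varepsilon_*$-Lipschitz on the $r_i/2$-neighborhood of $\mathcal O_i$, uniformly in $i$.

Let $\mathcal O_{i+1}$ be the set of $\lambda\in\mathcal O_i$ for which $u_i(\lambda)$ satisfies $\mathrm C_{K_i}(2\delta_{K_i})$. By Lemma 8,
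$$|\mathcal O_i\setminus\mathcal O_{i+1}|\le C\lambda_*/K_i .$$

Let $\lambda\in\mathcal U_{i+1}$, and choose $\lambda'\in\mathcal O_{i+1}$ with $|\lambda-\lambda'|<r_{i+1}$. Let $k\le i$. By (6.3) and the Lipschitz bound, the triples $(\alpha,\beta,R)$ for $u_i(\lambda)$ and $u_k(\lambda')$ differ by at most $Cr_{k+1}\le K_k^{-\tau-\chi}$. By (5.1), $u_i(\lambda)$ satisfies $\mathrm C_{K_k}(\delta_{K_k})$.

Proposition 12 now gives $u_{i+1}$ on $\mathcal U_{i+1}$, with error at most $2\mathfrak e_i^{7/4}\le\mathfrak e_{i+1}$. This completes the induction.

On $\bigcap\mathcal O_i$, the sequence $u_i$ converges in $\|\cdot\|'_{\sigma_0/2}$. The limit is a real normalized zero of $E$ and satisfies (3.1). The excluded part of $[\lambda_*,2\lambda_*]$ has relative measure at most $C/K_0\le C\varepsilon_*^{1/(2\chi\tau)}$. Letting $\lambda_*$ run through the large powers of two proves Theorem 1, with $\vartheta=1/(2\chi\tau)$. ∎

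### 6.3 Proof of Corollary 2

Use the auxiliary kernel $g(x,y)=x_1y_2+x_2y_1$, which is symmetric and harmonic. It adds to the flow the uniform velocity $(-\mathbf P_1,\mathbf P_2)$, where $\mathbf P=\int x\varpi\,dx$. For point vortices, $\mathbf P=\sum\Gamma_aq_a$.

The dynamics on $\{\mathbf P=0\}$ is unchanged. The symplectic complement of this subspace consists of the uniform translations. On it, $L_0$ acts as $\partial_\omega+\Gamma\operatorname{diag}(1,-1)$, with $\Gamma=\sum\Gamma_a\ne0$. This operator is invertible on $L^2$, and the twist matrix is unchanged. So Theorem 1 applies with the auxiliary kernel.

For the resulting patch solution, $\dot{\mathbf P}=\kappa^{-1}\Gamma(-\mathbf P_1,\mathbf P_2)$. Since $\mathbf P$ is bounded on $\mathbb R$, it vanishes identically. The added velocity is therefore zero, and the solution solves the true Euler equations. ∎

## 7. Tori in every domain

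Near a Lagrangian Diophantine torus there are analytic symplectic coordinates $(x,y)\in\mathbb T^d\times\mathbb R^d$ in which $H=\text{const}+\omega\cdot y+O(|y|^2)$. Up to an irrelevant sign, the twist is the symmetric matrix $T=\langle\partial_y^2H(\cdot,0)\rangle$. We use three facts.

**(a)** If $T$ is invertible, every analytic solution of $L_0\xi=0$ is tangent to the torus. Indeed, by (1.3), its $y$-component is constant and lies in $\ker T$.

**(b)** If (N2) fails, some analytic solution of $L_0\xi=0$ is tangent to the energy level but not to the torus. Indeed, choose $y\ne0$ with $Ty=0$ and $\omega\cdot y=0$, and solve for $x$.

**(c) Kolmogorov's theorem** (a consequence of [Sa, Theorem 1]). Let $H=\omega\cdot y+H_2(x,y)+f(x,y)$ be real-analytic on a fixed complex neighborhood of $\{y=0\}$. Suppose $\omega$ is Diophantine, $H_2=O(|y|^2)$, and $\langle\partial_y^2H_2(\cdot,0)\rangle$ is invertible. If $\sup|f|$ is small enough, then $H$ has an analytic Lagrangian invariant torus with frequency $\omega$ and invertible twist. Its parametrization is $C^1$-close to $x\mapsto(x,0)$. The threshold depends on $\omega$ only through its Diophantine constants.

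**Proposition 13.** *Suppose that $N$ vortices with positive circulations have a nondegenerate Lagrangian Diophantine torus. Then the same is true of $N+1$ vortices with suitable positive circulations. In the plane, this holds for the systems restricted to $\{\sum\Gamma_aq_a=0\}$.*

*Proof. Splitting a vortex.* Write $\Gamma_N=\Gamma'+\Gamma''$ with $\Gamma',\Gamma''>0$, and put $c_0=\Gamma'\Gamma''/4\pi$. By (N2) and the symmetry of $T$, the affine function $t\mapsto\det(T-t\,\omega\omega^{\mathsf T})$ is not identically zero. Choose the splitting so that $T-\omega\omega^{\mathsf T}/c_0$ is invertible.

Describe the pair by its center of vorticity $q_N$ and its separation
$$r=\sqrt{2I\,\Gamma_N/(\Gamma'\Gamma'')}\;(\cos s,\sin s).$$
Then $(s,I)$ are canonical variables. Up to a constant,
$$H_{N+1}=H_N(q)+c_0\log I+f(q,r),$$
with $f$ analytic and $f(q,0)=0$. The impulse $\sum\Gamma_aq_a$ does not involve $r$, so the argument below also applies to the restricted planar systems.

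Normalize $H_N=0$ on the given torus, and use the coordinates $(x,y)$ near it. For small $\delta>0$, the implicit function theorem describes the level $H_{N+1}=c_0\log\delta$ as
$$I=\delta J(x,y,s),\qquad J=e^{-H_N/c_0}+O(\sqrt\delta),$$
on a fixed complex neighborhood. This level is the zero set of
$$\tilde H=\nu I-c_0J,\qquad\nu=c_0/\delta .$$
The Hamiltonian $-c_0e^{-H_N/c_0}$ has the invariant torus $\{y=0\}$, with frequency $\omega$ and twist $T-\omega\omega^{\mathsf T}/c_0$.

*Existence of the torus.* Fix $\nu'$ so that $(\omega,\nu')$ is Diophantine. Introduce an extra canonical pair $(s',I')$ and put
$$H^\sharp=\tilde H+\nu'I'+II' .$$
Its unperturbed twist is invertible. By the usual measure estimate, every unit interval contains values of $\nu$ for which $(\omega,\nu,\nu')$ is Diophantine with fixed constants. For large such $\nu$, fact (c) gives a torus $\mathcal T^\sharp$ of $H^\sharp$ with this frequency and invertible twist.

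The quantity $I'$ is conserved, and $\dot s=\nu+I'$. So $I'=0$ on $\mathcal T^\sharp$. Being Lagrangian, $\mathcal T^\sharp$ is then invariant under translation in $s'$. This translation commutes with the flow. It is therefore translation of the last angle in the linearizing coordinates.

The quotient $\mathcal T$ is a Lagrangian torus of $\tilde H$ with frequency $(\omega,\nu)$. After a translation in $I$, it lies in $\{\tilde H=0\}$. On this level the Hamiltonian vector fields satisfy $X=a\tilde X$, with $a>0$ analytic. An analytic time change of a Diophantine linear flow is analytically conjugate to a linear flow with proportional frequency, as one sees by solving one cohomological equation. Hence $\mathcal T$ is a Diophantine torus of $H_{N+1}$.

*Nondegeneracy.* Suppose (N2) fails for $\mathcal T$, and take $\xi$ from (b). Since $\xi$ is tangent to the level,
$$0=\mathrm{Lie}_X\xi=a\,\mathrm{Lie}_{\tilde X}\xi-(\xi a)\tilde X .$$
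After adding to $\xi$ a suitable function times $\tilde X$, we have $\mathrm{Lie}_{\tilde X}\xi=b\tilde X$ with $b$ constant. The $s$-component of this equation is $\tilde X\xi_s=b\nu$. Taking the mean gives $b=0$.

The field $\partial_I$ also solves the linearized equation of $\tilde H$. So $\xi'=\xi-\langle\xi_I\rangle\partial_I$ is a solution. Extend it by setting $\xi'_{I'}=0$ and solving $\tilde X\xi'_{s'}=\xi'_I$. The result solves the linearized equation of $H^\sharp$ on $\mathcal T^\sharp$. By (a), it is tangent to $\mathcal T^\sharp$. So $\xi'$ is tangent to $\mathcal T$.

Now $0=d\tilde H(\xi')=-\nu\langle\xi_I\rangle$. Thus $\xi=\xi'$ is tangent to $\mathcal T$, which is a contradiction. ∎

**Proof of Theorem 3.** For one vortex, $H$ is a positive multiple of the Robin function $g(x,x)$. In the bounded domains considered, this function tends to $+\infty$ at $\partial\mathbf D$. In the simply connected case this follows from Koebe's quarter theorem.

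By Sard's theorem, $H$ has a nonempty compact regular level set. Each component is a periodic orbit, and hence a nondegenerate torus with $d=N=1$. In the plane, start instead from a rotating pair with center of vorticity at $0$.

Proposition 13 gives nondegenerate tori of every dimension $d$, with positive circulations. Apply Theorem 1, or Corollary 2, with $\pi\rho_a^2=\Gamma_a$. All patches then carry the same vorticity $\kappa^{-1}\varepsilon^{-2}$. Rescaling time makes this value equal to $1$. ∎
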